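\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}

\title[Non-simplicity in dimension three]{Non-simplicity of finitely generated groups of birational transformations in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, over any field, every finitely generated simple group of birational transformations of a threefold is finite. More precisely, a non-trivial finitely generated group of such transformations has a non-trivial finite quotient or an acylindrically hyperbolic quotient.
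\end{abstract}

\maketitle

\section*{Introduction}

Which groups of birational transformations are simple? For surfaces there is an efficient way to produce normal subgroups. The intersection form on the Picard--Manin space defines an infinite dimensional hyperbolic space, on which one can do small cancellation. S.~Cantat and S.~Lamy \cite{CL} showed in this way that the plane Cremona group over an algebraically closed field is not simple. A.~Lonjou \cite{Lon} extended this to all fields by means of the following criterion. Recall that a loxodromic isometry $f$ satisfies WPD if, for all $x$ and $r$, there is $n$ such that only finitely many elements of the group move both $x$ and $f^nx$ by at most $r$.

\begin{thm}[\cite{DGO,Osi}]\label{DGO}
Let $G$ be a group which is not virtually cyclic and acts on a Gromov hyperbolic space with a loxodromic WPD element. Then $G$ is acylindrically hyperbolic. In particular it is not simple, and it is SQ-universal: every countable group embeds in a quotient of $G$.
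\end{thm}

C.~Urech \cite{Ure} then studied arbitrary subgroups, and proved that every finitely generated simple group of birational transformations of a surface is finite.

In dimension three the intersection form is cubic, and no hyperbolic space comes with it. This reflects a real difficulty, since $\mathrm{SL}_3(\mathbb Z)$ acts by monomial maps without preserving any fibration. We show that the conclusion nevertheless survives.

\begin{thm}\label{simple}
Let $X$ be a variety of dimension at most $3$ over any field. Every finitely generated simple subgroup of $\Bir(X)$ is finite.
\end{thm}

This applies in particular to the Cremona group $\Bir(\mathbb P^3)$. It follows from our main result.

\begin{thm}\label{main}
Let $X$ be a variety of dimension at most $3$ over any field, and let $\Gamma\neq1$ be a finitely generated subgroup of $\Bir(X)$. If $\Gamma$ has no non-trivial finite quotient, then it has an acylindrically hyperbolic quotient.
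\end{thm}

\begin{cor}\label{SQ}
An infinite finitely generated group of birational transformations of a threefold has finite quotients of arbitrarily large order, or is SQ-universal.
\end{cor}

We reduce to a finite field and consider limits of classes of divisors and of curves, which we call \emph{points} and \emph{lines}. They form a compact incidence geometry. For $\mathrm{SL}_3(\mathbb Z)$ this geometry contains a projective plane. We obtain a WPD element as soon as we find two lines which do not meet and two points which are not collinear. Both come from the divisors contracted by $\Gamma$. Such a divisor has zero intersection with many lines, whereas each axiom of a projective plane would force this vanishing to spread too far. If $\Gamma$ fixes a point, it acts on a hyperbolic space, and we verify the weakened WPD property of \cite{Lon}.

Let us compare this with earlier work. The higher Cremona groups over $\mathbb C$ are not simple by J.~Blanc, S.~Lamy and S.~Zimmermann \cite{BLZ}; see also H.-Y.~Lin and E.~Shinder \cite{LS}. These authors construct homomorphisms on the whole group, which give no information about subgroups of their kernels. The action on divisorial valuations that we use was studied in \cite{CC,LU}, and the action on $b$-divisor classes in \cite{DF}. Lemma~\ref{J} is a quantitative form of an argument of J.-P.~Jouanolou \cite{Jou}, which S.~Cantat adapted to invariant hypersurfaces of rational maps. Our use of Frobenius follows \cite{Kee,Mus}, and \S\ref{s-lox} adapts classical arguments of H.~Furstenberg and of \cite{AMS} on linear groups. The incidence arguments are specific to threefolds, and we do not treat higher dimensions.

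Section~1 contains the reductions and introduces lines. Section~2 develops the incidence geometry. Section~3 treats groups which fix a point, and Section~4 treats the others and concludes.

\section{Limit classes of curves}

Throughout, $\Gamma$ is as in Theorem~\ref{main} and has no non-trivial finite quotient. It is therefore perfect and not virtually cyclic, and it acts trivially on every finite set and on every finitely generated abelian group. The same holds for its non-trivial quotients. The letters $c,C$ denote positive constants, and $\asymp$ means equality up to a bounded factor.

\subsection{Reduction to a finite field}

\begin{lem}\label{red}
After replacing $\Gamma$ by a non-trivial quotient, we may assume that $\Gamma\subset\Aut_k(K)$, where $K$ is a function field of transcendence degree $d\in\{2,3\}$ with finite field of constants $k$, and that:
\begin{enumerate}
\item every $\Gamma$-invariant field $k\subsetneq L\subset K$ has transcendence degree $d$;
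\item every $\Gamma$-orbit of divisorial valuations is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\Gamma$ acts birationally and non-trivially in dimension $e$ over some field. After passing to the algebraic closure and to a reduced component, the variety is geometrically integral. Spread it out, together with the generators, over a finitely generated ring, as in \cite{Cor}. At a general closed point the generators specialize to birational maps, the relations persist, and some generator stays non-trivial. So $\Gamma$ acts non-trivially in dimension $e$ over a finite field.

Choose such an action of minimal dimension $d$, and replace $\Gamma$ by its image. Curves over finite fields have finite automorphism groups, so $d\ge2$. If $L$ contradicts (1), minimality shows that $\Gamma$ acts trivially on $L$, and then trivially on $K/L$, which is absurd. If (2) fails, $\Gamma$ fixes a valuation ring $(R,\mathfrak m)$. It acts trivially on $R/\mathfrak m$ by minimality. So its image in $\Aut(R/\mathfrak m^n)$ is solvable, hence trivial, for all $n$. This is again absurd.
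\end{proof}

Let $p$ be the characteristic of $k$. A \emph{model} is a smooth projective model of $K$. We freely use resolution of singularities, of maps and of divisors in dimension at most three \cite{CP,CJS}. Fix a model $X$ and a very ample divisor $H$ on it.

\subsection{Visible and hidden valuations}

Let $V(Y)$ be the set of prime divisors of a variety $Y$, viewed as valuations. A divisorial valuation is \emph{visible} if it lies in $V(X)$, and \emph{hidden} otherwise. It is \emph{essential} if its orbit contains infinitely many hidden valuations. For $\gamma\in\Gamma$, the sets $V(X)$ and $\gamma V(X)=V(\gamma X)$ differ by a finite set. As $\Gamma$ is finitely generated, only finitely many orbits contain both visible and hidden valuations.

\begin{prop}\label{orbit}
Some orbit $\cO$ contains infinitely many visible and infinitely many hidden valuations.
\end{prop}

\begin{proof}
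Otherwise $V(X)$ differs by a finite set from an invariant set. Write the latter as $V(U)$, with $U$ smooth and quasi-projective. The group $\Pic(U)$ is finitely generated, so $\Gamma$ acts trivially on it. Take a very ample linear system on $U$ and a finite set $1\in F\subset\Gamma$. The translates of this system by $F$ lie in a single divisor class. They span a linear system which embeds all the $\gamma U$, $\gamma\in F$, as open subsets of one projective variety. Their union $W=W_F$ is smooth and quasi-projective, and $Z=W\setminus U$ has codimension at least $2$.

We bound $Z$ by geometric $\ell$-adic cohomology. Let $d=3$. In the exact sequence
\[H^3(U)\to H^4_Z(W)\to H^4(W),\]
the curves of $Z$ form a basis of the middle term. By the hard Lefschetz theorem on a smooth projective compactification of $W$, their classes in $H^4(W)$ lie in the product of a fixed ample class with $H^2(W)=H^2(U)$. So $Z$ contains at most $b_3(U)+b_2(U)$ curves. Replace $U$ by a $W_F$ for which this number is maximal, and consider only larger $F$. Now $Z$ is finite, as it already is when $d=2$. The same sequence in degree $2d$ gives $\#Z\le b_{2d-1}(U)+1$.

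Thus $W_F$ is independent of $F$ for large $F$, and $\Gamma$ acts on it by automorphisms. It acts trivially on the points over each finite field, a contradiction.
\end{proof}

\subsection{Lines and their masses}

A \emph{class} is an element of $\varinjlim_Y N^1(Y)_{\mathbb R}$, where $Y$ runs over the models. We write $D\le D'$ if $D'-D$ is pseudo-effective, and $|D|=D\cdot H^{d-1}$. Siu's inequality \cite[Theorem 2.2.15]{Laz} states that
\begin{equation}\label{siu}
D\le d\,\frac{D\cdot A^{d-1}}{A^d}\,A\qquad(D,A\text{ nef},\ A^d>0).
\end{equation}
For $x\in\Gamma$ put
\[H_x=xH,\qquad a(x)=H_x^{d-1}\cdot H,\qquad b(x)=|H_x|=a(x^{-1}),\qquad \alpha_x=H_x^{d-1}/a(x).\]
By \eqref{siu}, $a(xy)\le Ca(x)a(y)$, and a bound on $a(x)$ bounds the degree of the graph of $x$. Since $k$ is finite, $a$ and $b$ tend to infinity on $\Gamma$.

We view $\alpha_x$ as a linear form on classes. A \emph{line} is a pointwise limit of forms $\alpha_x$ with $x\to\infty$. The closed convex hull $\cC$ of the lines is compact. Its elements are non-negative on pseudo-effective classes. The group $\Gamma$ acts linearly on the cone $\mathbb R_{>0}\cC$, and on lines after renormalizing so that $\alpha\cdot H=1$.

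Let $\alpha$ be in this cone. If $v\in V(Y)$, let $E_Y$ be the corresponding divisor. The \emph{mass} of $\alpha$ at $v$ is the decreasing limit
\[\alpha(v)=\lim_Y\alpha\cdot E_Y.\]
We say that $\alpha$ is \emph{null at $v$} if $\alpha(v)=0$. The canonical class $K_Y$ increases with $Y$, and $K_Y\cdot H_x^{d-1}=K_X\cdot H^{d-1}$ when $Y$ dominates $xX$. Hence
\[\kappa(\alpha):=\sup_Y\alpha\cdot K_Y\le0.\]
The function $\kappa$ is $\Gamma$-invariant, and $\tau_Y(\alpha):=\kappa(\alpha)-\alpha\cdot K_Y$ decreases to $0$.

\begin{lem}\label{mass}
\begin{enumerate}
\item $\sum_{v\notin V(Y)}\alpha(v)\le\tau_Y(\alpha)$, and $\tau_{xX}(\alpha)\le C\,\alpha\cdot H_x$.
\item If $\Delta\subset Y$ has simple normal crossings, then $\alpha\cdot\Delta\le\sum_{v\subset\Delta}\alpha(v)+2\tau_Y(\alpha)$.
\item If $\alpha_n\to\alpha$, then $\limsup\alpha_n(v)\le\alpha(v)$. If moreover $\kappa(\alpha_n)=\kappa(\alpha)$, then $\alpha_n(v)\to\alpha(v)$.
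\end{enumerate}
\end{lem}

\begin{proof}
On a higher model, $K_{Y'}-K_Y=\sum a_FF$, where $a_F\ge1$ for each exceptional divisor $F$. Together with $-K_X\le CH$, this gives (1). The multiplicity of $F$ in the pull-back of $\Delta$ is at most $a_F+1\le2a_F$, which gives (2). The first part of (3) holds because $\alpha(v)$ is an infimum of continuous functions. The second follows from (2) with $\Delta=E_Y$, since $\tau_Y(\alpha_n)\to\tau_Y(\alpha)$.
\end{proof}

\begin{lem}\label{null}
Let $f\in\Gamma$, and let $\alpha_\pm$ be lines with $f^{\pm1}\alpha_\pm=\lambda_\pm\alpha_\pm$ and $\lambda_\pm>1$. Let $v$ be essential and $F\subset\Gamma$ finite. There is $\gamma\in\Gamma$ such that, for every $u\in F$, one of $\gamma u\alpha_+$ and $\gamma u\alpha_-$ is null at $v$.
\end{lem}

\begin{proof}
Suppose that $w$ is hidden and $\alpha_+(w)\alpha_-(w)>0$. Since $\alpha_\pm(f^{\mp n}w)=\lambda_\pm^n\alpha_\pm(w)$, Lemma~\ref{mass}(1) shows that $f^nw$ is visible for large $|n|$. Only finitely many $f$-orbits contain both visible and hidden valuations, so there are only finitely many such $w$. Choose $\gamma$ so that all the $u^{-1}\gamma^{-1}v$ are hidden and avoid this finite set.
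\end{proof}

\subsection{Heights and logarithmic forms}

For $\psi\in K$, let $[\psi]$ be the nef class given by the polar divisor of $\psi$ on a model where $\psi$ is a morphism. Its \emph{height} is $h_\alpha(\psi)=\alpha\cdot[\psi]$. Heights are subadditive for sums and products. So the functions of height zero form a field. Its transcendence degree is less than $d$, because $\alpha$ is positive on big classes.

A \emph{logarithmic form} is a form $d\varphi/\varphi$ with $\varphi\in K^*$. Its residue at $v$ is $v(\varphi)$ modulo $p$, and its \emph{poles} are the divisorial valuations with non-zero residue. Its $\alpha$-\emph{mass} is the sum of the $\alpha(v)$ over its poles. The group $\Pic(Y)/p$ is finite. If two prime divisors of $Y$ have the same image in it, some logarithmic form has exactly these two poles in $V(Y)$.

\begin{lem}\label{J}
Let $\omega_0=\sum_{i=1}^r\psi_i\omega_i$ be a relation between logarithmic forms, with $\omega_1,\dots,\omega_r$ independent over $K$. Let $P$ be the set of all poles of $\omega_0,\dots,\omega_r$. Then $h_\alpha(\psi_i)\le\sum_{v\in P}\alpha(v)$.
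\end{lem}

\begin{proof}
Choose a model $Y$ on which $P\cap V(Y)$ forms a simple normal crossings divisor $\Delta$. Then $v(\Delta)\ge1$ for every $v\in P$. Let $\Delta_x$ be the reduced divisor defined by $P$ on $xX$. Embed $\Omega^r_X$ in a sum of copies of the line bundle $mH$. By Cramer's rule, $\psi_i$ is a ratio of two sections of $\Omega^r_{xX}(\Delta_x)$, hence of two sections of $\Delta_x+mH_x$. Therefore
\[[\psi_i]\cdot H_x^{d-1}\le\Delta_x\cdot H_x^{d-1}+mH^d\le\Delta\cdot H_x^{d-1}+mH^d.\]
Dividing by $a(x)$, we get $h_\alpha(\psi_i)\le\alpha\cdot\Delta$ for lines, and so on the whole cone. Apply Lemma~\ref{mass}(2) and let $Y$ grow.
\end{proof}

\begin{lem}\label{few}
Let $\eps\ge0$, and suppose that $h_\alpha(\psi)>4\eps$ for all $\psi\notin k$. Then only finitely many logarithmic forms have $\alpha$-mass at most $\eps$. Moreover, $\alpha$ has positive mass at some essential valuation.
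\end{lem}

\begin{proof}
Take a maximal $K$-independent family among the forms in question. By Lemma~\ref{J}, the others are combinations of these with coefficients in $k$.

By Lemma~\ref{red}(2), only finitely many hidden valuations are not essential. Choose $Y$ dominating $X$ and containing them. Infinitely many divisors $E_0,E_1,\dots$ of $\cO\cap V(Y)$ agree in $\Pic(Y)/p$. The pairs $(E_0,E_n)$ give infinitely many forms whose poles are all essential. They cannot all have mass zero.
\end{proof}

Let $\mu$ be the uniform measure on a finite symmetric generating set of $\Gamma$.

\begin{prop}\label{stat}
No $\alpha\in\cC$ satisfies $\sum_s\mu(s)s\alpha=\alpha$. In particular $\Gamma$ fixes no line.
\end{prop}

\begin{proof}
For such an $\alpha$, the field of functions of height zero is invariant, hence equal to $k$. By Lemma~\ref{few}, the function $v\mapsto\alpha(v)$ is non-zero on some essential orbit. It is harmonic on the Schreier graph of this orbit, so it is positive there. It is also summable on the hidden vertices.

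For small $t>0$, the hidden vertices of mass less than $t$ form a non-empty proper subset $Z$, all of whose neighbours are hidden. Sum the harmonicity relation over $Z$. The edges inside $Z$ cancel, so the sum of $\alpha(w)-\alpha(v)$ over the edges from $v\in Z$ to $w\notin Z$ is zero. But each term is positive, a contradiction. The last assertion follows because $\Gamma$ has no non-trivial character.
\end{proof}

\begin{cor}\label{nonel}
Let $\langle\cdot,\cdot\rangle$ be an invariant symmetric form on classes with one positive direction, non-negative on nef classes, with $\langle H,H\rangle=1$. Suppose that $\alpha\cdot D\le C\langle H,D\rangle$ for all lines $\alpha$ and all nef $D$. Then $\Gamma$ has two independent loxodromic elements on the associated real hyperbolic space $\HH$.
\end{cor}

\begin{proof}
Otherwise $\Gamma$ has bounded orbits, or fixes a boundary point together with its horospheres, on which it acts by Euclidean isometries. In both cases $\langle H,H_x\rangle\le Cn^2$ if $x$ has word length at most $n$. Applying the hypothesis to $x$ and $x^{-1}$, we get $cn^{-2}\le x\alpha\cdot H\le Cn^2$ for $\alpha\in\cC$. By the Schauder--Tychonoff theorem, $\sum\mu(s)s$ has an eigenvector in $\cC$. These bounds force its eigenvalue to be $1$, contrary to Proposition~\ref{stat}.
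\end{proof}

If $d=2$, this applies to the intersection form. The action on $\HH$ is then proper, so loxodromic elements satisfy WPD and Theorem~\ref{main} holds. \emph{From now on $d=3$.}

\section{The geometry at infinity of a threefold}

\subsection{Two applications of Frobenius}

Let $\cN$ be the set of rational classes $D$ with $|D|=1$ which are ample on some model. The first lemma is a form of Demailly's regularization.

\begin{lem}\label{reg}
For each $N\ge1$ there is a finite set $\cN_N$ of nef classes with the following property. For every $D\in\cN$ there is $D^{(N)}\in\cN_N$ such that $D^{(N)}-D$ is the sum of an ample $\mathbb Q$-divisor on $X$ and an effective $\mathbb Q$-divisor exceptional over $X$, and $\alpha_x\cdot(D^{(N)}-D)\le C/N$ for all $x\in\Gamma$.
\end{lem}

\begin{proof}
Let $D_X$ be the push-forward of $D$ to $X$. A free multiple $mD$ defines a linear system on $X$ whose base ideal $\mathfrak a$ has codimension at least $2$. Then $mD=mD_X-Z(\mathfrak a)$, where $Z(\mathfrak a)$ is the divisor of $\mathfrak a$ on a resolution. Choose a Cartier divisor $L$ on $X$ such that $L-ND_X$ and $K_X+L+3H-ND_X$ are ample and at most $CH$.

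Let $\mathfrak b$ be the test ideal of $\mathfrak a^{N/m}$. For large $e$, $\mathfrak b\,\omega_X$ is the image under the Cartier operator of $F^e_*(\mathfrak a^{n}\omega_X)$, where $n=\lceil p^eN/m\rceil$. After twisting by $L+3H$, this sheaf is a quotient of a sum of copies of $F^e_*\bigl(\omega_X(p^e(L+3H)-nmD_X)\bigr)$. The latter is $0$-regular by Fujita vanishing, hence globally generated; compare \cite[Theorem 4.1]{Mus}. So
\[D^{(N)}=\bigl(K_X+L+3H-Z(\mathfrak b)\bigr)/N\]
is nef. For fixed $N$ there are finitely many possible line bundles $L$, and each has finitely many linear systems, since $k$ is finite.

Test ideals are subadditive and are contained in multiplier ideals \cite{HY}. Hence $0\le Nw(\mathfrak a)/m-w(\mathfrak b)\le a_w+1\le 2a_w$ for each hidden $w$, where $a_w$ is its discrepancy over $X$. Finally, $\alpha_x\cdot(K_Y-K_X)\le C$ for all $x$ and $Y$.
\end{proof}

\begin{lem}\label{flat}
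Let $\alpha_1,\alpha_2,\beta$ be lines with $\beta\le M(\alpha_1+\alpha_2)$ on nef classes. Suppose that for every $\eps>0$ there are three algebraically independent functions of $(\alpha_1+\alpha_2)$-height at most $\eps$. Then $\beta(v)\le M(\alpha_1(v)+\alpha_2(v))$ for every $v$.
\end{lem}

\begin{proof}
Put $\alpha=\alpha_1+\alpha_2+\beta$. We may assume that $\beta(v)>0$. Let $\psi_1,\psi_2,\psi_3$ be such functions. Let $Z$ be the normalization of the corresponding $(\mathbb P^1)^3$ in $K$, and let $A$ be the sum of the three polar divisors. Then $A$ is ample and globally generated on $Z$, and $\alpha\cdot A=O(\eps)$. By Serre vanishing and regularity, $F^e_*\mathcal F(4A)$ is globally generated for every coherent sheaf $\mathcal F$ on $Z$ and large $e$ \cite{Kee}; here the twist is taken after the push-forward. Let $\pi\colon Y\to Z$ be a model on which $v$ is a smooth divisor $E_Y$.

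First take $\mathcal F=\pi_*\omega_Y$ and apply the Cartier operator $e-1$ times. We find that $H^0(Y,K_Y+4pA)$ spans $\Omega^3_K$ over $K^p$. So three ratios of its elements have independent differentials. These ratios have $\alpha$-height $O(\eps)$, since $\alpha\cdot K_Y\le0$. We start again with them, and may thus assume that $\omega=d\psi_1\wedge d\psi_2\wedge d\psi_3\ne0$.

The divisor of $\omega$ on $Y$ is $R-2A$, with $R$ effective and $\alpha\cdot R=O(\eps)$. As $\alpha(v)>0$, for small $\eps$ the divisor $E_Y$ is contained neither in $R$ nor in $A$. So $(\psi_1,\psi_2,\psi_3)$ is \'etale, and $\pi$ is an isomorphism, at its generic point. Now take $\mathcal F=\pi_*\omega_Y(E_Y)$. The Cartier operator $F^e_*\mathcal F\to\mathcal F$ is surjective at that point. Hence some section $\omega'$ of $K_Y+E_Y+4A$ has a pole along $E_Y$. The function $\chi=\omega'/\omega$ has a pole at $v$, and its polar divisor on $Y$ is at most $E_Y+R+2A$. Therefore
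\[\beta(v)\le h_\beta(\chi)\le M(\alpha_1+\alpha_2)\cdot E_Y+O(\eps).\]
Let $Y$ grow, and then let $\eps\to0$.
\end{proof}

\subsection{Points and incidence}

Let $\Pi$ be the separated completion of $\cN$ for the distance $\sup_x|\alpha_x\cdot(D-D')|$. Its elements are the \emph{points}. Each nef class with $|D|=1$ defines a point; we put $\eta_x=H_x/b(x)$. For a linear form, put $\|\alpha\|=\sup_{\cN}|\alpha\cdot D|$.

By Lemma~\ref{reg}, $\Pi$ is compact, and pointwise convergence agrees with norm convergence on the compact set $\Lambda$ formed by the $\alpha_x$ and the lines. The pairing extends continuously to $\Lambda\times\Pi$, and $\Gamma$ acts projectively on both spaces. We write $\eta\in\alpha$, and say that $\eta$ \emph{lies on} the line $\alpha$, if $\alpha\cdot\eta=0$. Every line contains a point, since $\alpha_x\cdot\eta_x=H^3/(a(x)b(x))\to0$.

Let $P,Q,D,\Omega$ be non-zero nef classes. By the Hodge index theorem, the form $(A,B)\mapsto AB\Omega$ has one positive direction. The Cauchy--Schwarz inequality on $D^\perp$ gives
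\begin{equation}\label{H1}
(PQ\Omega)(D^2\Omega)\le2(PD\Omega)(QD\Omega).
\end{equation}
Applied on $H^\perp$ to the vector $P/(PH\Omega)-Q/(QH\Omega)$, and combined with \eqref{siu}, it gives
\begin{equation}\label{H2}
\Bigl\|\frac{P\Omega}{PH\Omega}-\frac{Q\Omega}{QH\Omega}\Bigr\|^2\le C\,\frac{(PQ\Omega)\,|\Omega|}{(PH\Omega)(QH\Omega)}.
\end{equation}

\begin{lem}\label{inc}
\begin{enumerate}
\item Let $\alpha$ be a line, and let $D_n$ be nef with $|D_n|$ bounded and $\alpha\cdot D_n\to0$. Then $\|D_n^2-(D_n^2H)\alpha\|\to0$.
\item If $D,D'\in\cN$ are at distance at least $\delta$, then $(D+D')^2H\ge c(\delta)>0$.
\item Two distinct lines have at most one common point. If $D_n\in\cN$ tends to such a point, then $D_n^2H\to0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{siu} we may assume that $D_n^2H\ge c$. Let $\alpha_{x_n}\to\alpha$, and write $P=H_{x_n}$ and $D=D_n$. By \eqref{H1}, $PDH\ge c|P|$. So \eqref{H2} with $Q=D$ and $\Omega=P$ gives $PD/(PDH)\to\alpha$. In particular $PD^2/(PDH)\to0$. Now \eqref{H2} with $Q=\Omega=D$ gives $D^2/(D^2H)\to\alpha$.

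(2) Suppose that $D_n\to\eta$, $D_n'\to\eta'$ and $(D_n+D'_n)^2H\to0$. Fix $x$, and apply \eqref{H2} to the pair $D_n,D'_n$. With $\Omega=H$ we get $(D_n-D'_n)HH_x\to0$. With $\Omega=H_x$ we then get $(D_n-D'_n)H_x^2\to0$. So $\eta=\eta'$, and (2) follows by compactness.

(3) follows from (1) and (2).
\end{proof}

Put $\eps(x)=\sqrt{b(x)}/a(x)$. When this number is small, $x$ is close to an operator of rank one.

\begin{lem}\label{rk}
For all $x\in\Gamma$, $\alpha\in\Lambda$ and $\eta\in\Pi$,
\[\Bigl|\frac{x\alpha\cdot\eta}{a(x)}-(\alpha\cdot\eta_{x^{-1}})(\alpha_x\cdot\eta)\Bigr|\le C\eps(x).\]
\end{lem}

\begin{proof}
We may take $\alpha=\alpha_y$. Put $P=H_{xy}$, $Q=H_x$ and $\theta=\alpha\cdot\eta_{x^{-1}}\le C$, and write $a=a(x)$, $b=b(x)$. Then $x\alpha=P^2/(P^2Q)$ and $P^2H=\theta a\,P^2Q$. By \eqref{H1} with $\Omega=P$ we have $PQH\ge\theta a\,PQ^2/2$, and by \eqref{siu} we have $|P|\le Cb\,PQ^2$. So the right side of \eqref{H2} is at most $Cb/(\theta a)^2$, both for $\Omega=P$ and for $\Omega=Q$. Hence $\|P^2/(P^2H)-\alpha_x\|\le C\eps(x)/\theta$. Multiply by $\theta$.
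\end{proof}

\section{The WPD property when a point is fixed}

\begin{prop}\label{fixed}
If $\Gamma$ fixes a point $\xi\in\Pi$, then it is acylindrically hyperbolic.
\end{prop}

\subsection{A hyperbolic space}

As $\Gamma$ is perfect, $H_x^2\cdot\xi=1$ for all $x$. So $\xi$ lies on every line, and there are several lines by Proposition~\ref{stat}. Let $D_n\to\xi$ in $\cN$; then $D_n^2H\to0$. After extracting a subsequence, we can define
\[\langle A,B\rangle=\lim ABD_n.\]
This form has one positive direction. By Lemma~\ref{inc} and \eqref{H2}, it does not depend on the sequence, so it is invariant. Apply \eqref{siu} with $A=H+tD_n$, evaluate on a line $\alpha$, and let $n$ and then $t$ tend to infinity. We get $\alpha\cdot D\le2\langle H,D\rangle$ for nef $D$. So Corollary~\ref{nonel} applies. Let $L\subset\partial\HH$ be the limit set. We view its elements as isotropic vectors $\theta$ in the completed space, with $\langle\theta,H\rangle=1$.

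Each $\theta\in L$, regarded as a linear form, is a line. Indeed, by \eqref{H2} with $P=\Omega=H_x$ and $Q=D_n$,
\[\Bigl\|\alpha_x-\frac{\langle H_x,\cdot\rangle}{\langle H_x,H\rangle}\Bigr\|^2\le\frac{C\,b(x)}{a(x)\langle H_x,H\rangle}.\]
Take $x=f^{\pm n}$ with $f$ loxodromic, choosing the sign so that $b(x)\le a(x)$. This shows that one element of $L$ is a line, and its orbit is dense in $L$.

Put $h(\psi)=\langle H,[\psi]\rangle$. For $\theta\ne\theta'$ in $L$, the vector $\theta+\theta'$ has positive square. So it is comparable with $\langle H,\cdot\rangle$ on nef classes.

\begin{lem}\label{gap}
The height $h$ is bounded below by a positive constant on $K\setminus k$.
\end{lem}

\begin{proof}
Suppose not. Consider the algebraic closure in $K$ of the field generated by the functions with $h\le\eps$. It is independent of $\eps$ for small $\eps$. It is invariant, because $h(\gamma\psi)\le C_\gamma h(\psi)$. So it equals $K$.

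Let $v$ be essential. By Lemma~\ref{null}, applied to the ends of a loxodromic axis, two distinct elements of $L$ are null at $v$. By Lemma~\ref{flat}, all elements of $L$ are null at $v$. Lemma~\ref{few}, with $\eps=0$ and $\alpha=\theta+\theta'$, now gives a non-constant function with $h=0$. But such functions form an invariant field of transcendence degree less than $3$. This contradicts Lemma~\ref{red}.
\end{proof}

\subsection{Discreteness along an axis}

Let $\sigma=(\theta,\theta')$ be a pair of distinct elements of $L$. Let $U_\delta(\sigma)$ be the set of $g\in\Gamma$ which move both vectors by less than $\delta$ in the Hilbert norm. For $\delta\le1$, these $g$ and their inverses have bounded operator norm. Put
\[K_\sigma=\{\psi\in K: U_\delta(\sigma)\psi\text{ is finite for some }\delta>0\}.\]
This is a subfield, algebraically closed in $K$, and $K_{\gamma\sigma}=\gamma K_\sigma$.

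\begin{lem}\label{anchor}
There is a pair $\sigma$ with $K_\sigma\ne k$.
\end{lem}

\begin{proof}
Let $z\in\Gamma$. Since the action is non-elementary, some geodesic $\sigma$ with ends in $L$ passes within a bounded distance of both $H$ and $H_z$. So there are positive combinations $\alpha,\alpha'$ of its ends which are comparable on nef classes with $\langle H,\cdot\rangle$ and $\langle H_z,\cdot\rangle$ respectively. The constants do not depend on $z$. By Lemma~\ref{gap}, there is $\eps>0$ independent of $z$ such that $h_\alpha$ and $h_{\alpha'}$ exceed $12\eps$ on $K\setminus k$. We first observe:

\smallskip
$(*)$ \emph{For each $\delta>0$, only finitely many $v$ satisfy $\delta\le\alpha(v)<\eps$. The same holds for $\alpha'$.}
\smallskip

Indeed, they all lie on any model $Y$ with $\tau_Y(\alpha)<\delta$. If there were infinitely many, the pairs with equal image in $\Pic(Y)/p$ would give infinitely many logarithmic forms of mass at most $3\eps$. This contradicts Lemma~\ref{few}.

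The cardinality of $V(X)\setminus V(zX)$ is unbounded. Otherwise $V(X)$ would differ from an invariant set by a finite set \cite{BPP}, contrary to Proposition~\ref{orbit}. By Lemma~\ref{mass}(1), all but $C/\eps$ elements of $V(X)\setminus V(zX)$ satisfy $\alpha'(v)<\eps$. Likewise, all but $C/\eps$ hidden valuations satisfy $\alpha(v)<\eps$.

Let $W$ be the $\mathbb F_p$-space of logarithmic forms whose visible poles satisfy $\alpha'(v)<\eps$ and whose hidden poles satisfy $\alpha(v)<\eps$. Counting linear conditions, we can choose $z$ so that $\#W>(\#k)^3$. Then some element of $W$, expressed in a maximal $K$-independent subset of $W$, has a coefficient $\psi\notin k$. We claim that $\psi\in K_\sigma$. It is enough to show that, if $\omega\in W$ and $g_n\in U_{1/n}(\sigma)$, then $g_n\omega$ has a constant subsequence.

By Lemma~\ref{mass}(3), $\alpha(g_nv)=(g_n^{-1}\alpha)(v)\to\alpha(v)$ for every $v$, and similarly for $\alpha'$. Note that $\alpha$ and $\alpha'$ are null at the same valuations. Choose $Y$ with $\tau_Y(\alpha)<\eps$. By $(*)$, we may assume that $g_nv$ is independent of $n$ for each pole $v\in V(Y)$ of $\omega$ with $\alpha(v)>0$. The residues at these $g_nv$ cancel in the logarithmic form $g_n\omega-g_m\omega$. So its $\alpha$-mass is at most
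\[\tau_Y(g_n^{-1}\alpha)+\tau_Y(g_m^{-1}\alpha)+o(1),\]
which is less than $3\eps$ for large $n,m$. By Lemma~\ref{few}, this difference takes finitely many values.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fixed}]
Given $\delta$, we have $U_{\delta'}(\sigma')\subset U_\delta(\sigma)$ for $\sigma'$ near $\sigma$ and $\delta'$ small. As $K_\sigma$ is finitely generated, $K_\sigma\subset K_{\sigma'}$ for $\sigma'$ near $\sigma$. Choose $\sigma$ such that $K_\sigma$ has maximal transcendence degree. Then $K_{\sigma'}=K_\sigma\neq k$ near $\sigma$. Loxodromic axes are dense, so we may assume that $\sigma$ is the axis of some $f\in\Gamma$.

Suppose that $\gamma$ does not send the attracting end of $f$ to the repelling one. Then $f^n\gamma f^n$ is loxodromic with axis near $\sigma$ for large $n$. So it preserves $K_\sigma$, and hence so does $\gamma$. Such elements generate $\Gamma$. By Lemma~\ref{red}, $K_\sigma=K$, so $U_\delta(\sigma)$ is finite for some $\delta$.

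Let $w$ be on the axis. For $n$ large and $r>0$ small, the elements moving both $f^{-n}w$ and $f^nw$ by at most $r$ lie in $U_\delta(\sigma)$. By \cite[Proposition 11]{Lon}, finiteness of this set for a single $r>0$ implies that $f$ satisfies WPD.
\end{proof}

\section{The WPD property when no point is fixed}

We now assume that $\Gamma$ fixes no point of $\Pi$. A group with infinitely many ends splits over a finite subgroup by Stallings' theorem, and is acylindrically hyperbolic. So we also assume that $\Gamma$ has one end. Then \emph{the stabilizer of each $v\in\cO$ is infinite}. Otherwise $\{\gamma:\gamma v\text{ is visible}\}$ would be an almost invariant subset of $\Gamma$, infinite and with infinite complement.

\subsection{Loxodromic elements}\label{s-lox}

\begin{lem}\label{gen}
Any finite family of conditions of the form $u^{\pm1}\eta\notin\alpha$, where $\eta$ is a point and $\alpha$ a line, is satisfied by some $u\in\Gamma$.
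\end{lem}

\begin{proof}
Let $\nu$ be a $\mu$-stationary probability measure on $\Pi$. It has no atom, since the heaviest atoms would form a finite invariant set. So two distinct lines meet in a null set. If some line had positive measure, the heaviest lines would form a finite invariant set, contrary to Proposition~\ref{stat}. Every limit of Ces\`aro averages of $\mu^{*n}*\delta_\eta$ is stationary, and lines are closed. As $\mu$ is symmetric, each condition fails with Ces\`aro probability tending to zero.
\end{proof}

We call such elements $u$ \emph{generic}. By induction, any line has arbitrarily many distinct translates of which no three are concurrent.

\begin{lem}\label{close}
Suppose that $\eps(x_n)\to0$, $\alpha_{x_n}\to\alpha$ and $\eta_{x_n^{-1}}\to\eta\notin\alpha$. For large $n$, the element $f=x_n$ fixes a line $\alpha'$ and a point $\eta'$, which tend to $\alpha$ and $\eta$. Moreover, there are $\lambda\asymp a(x_n)$ and $c_f>0$ such that, uniformly on $\Lambda\times\Pi$,
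\begin{equation}\label{asym}
\lambda^{-j}\,f^j\beta\cdot\zeta\longrightarrow c_f\,(\beta\cdot\eta')(\alpha'\cdot\zeta)\qquad(j\to+\infty).
\end{equation}
\end{lem}

\begin{proof}
By Lemma~\ref{rk}, $f$ maps a fixed small neighbourhood $U$ of $\alpha$ into a much smaller one, and multiplies the value on $H$ by at least $c\,a(f)$. The same holds for $f^{-1}$ near $\eta$. Thus $\alpha_{f^j}$ and $\eta_{f^{-j}}$ stay near $\alpha$ and $\eta$, and $a(f^j)\ge(c\,a(f))^j$. Since $b(f^j)\le(Cb(f))^j$, we get $\eps(f^j)\le(C\eps(f))^j\to0$.

By Lemma~\ref{rk} again, the nested sets $f^jU$ shrink to a line $\alpha'=\lim\alpha_{f^j}$. Similarly $\eta_{f^{-j}}\to\eta'$. Write $f\alpha'=\lambda\alpha'$. Then $\lambda^j=a(f^j)\,\alpha'\cdot\eta_{f^{-j}}$, and \eqref{asym} follows from Lemma~\ref{rk}.
\end{proof}

A sequence $x_n$ is \emph{regular} if $\eps(x_n)\to0$ and $\eps(x_n^{-1})\to0$. A \emph{flag} $(\xi,\alpha)$ is a limit of $(\eta_{x_n},\alpha_{x_n})$ along a regular sequence; then $\xi\in\alpha$. Flags form a compact invariant set, and it is not empty. Indeed, $\log(a/b)$ is Lipschitz on the Cayley graph and has opposite values at $x$ and $x^{-1}$. As $\Gamma$ has one end, there is a sequence $x_n\to\infty$ with $a(x_n)\asymp b(x_n)$, and this sequence is regular.

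Two flags $(\xi,\alpha)$ and $(\xi',\alpha')$ are \emph{opposite} if $\xi\notin\alpha'$ and $\xi'\notin\alpha$. Opposite flags exist by Lemma~\ref{gen}. We call $f$ \emph{loxodromic} if $(f^j)$ is regular and both $f$ and $f^{-1}$ satisfy \eqref{asym} with $\lambda>1$ and $\eta'\notin\alpha'$. It then has opposite attracting and repelling flags $(\xi_+,\alpha_+)$ and $(\xi_-,\alpha_-)$.

\begin{lem}\label{dense}
Every pair of opposite flags is a limit of pairs formed by the attracting and repelling flags of loxodromic elements.
\end{lem}

\begin{proof}
Let $(\xi,\alpha)$ and $(\xi',\alpha')$ come from regular sequences $x_n$ and $y_n$. We may assume that $x_n^{-1}$ and $y_n^{-1}$ also converge to flags. Put $f_n=x_nuy_n^{-1}$ with $u$ generic. Two applications of Lemma~\ref{rk} give
\[\frac{f_n\beta\cdot\zeta}{a(x_n)a(y_n^{-1})}\longrightarrow c\,(\beta\cdot\xi')(\alpha\cdot\zeta),\qquad c>0.\]
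So $\eps(f_n)\le C\eps(x_n)\eps(y_n^{-1})$, $\alpha_{f_n}\to\alpha$ and $\eta_{f_n^{-1}}\to\xi'$. Lemma~\ref{close} applies to $f_n$, and by symmetry to $f_n^{-1}$.
\end{proof}

\begin{lem}\label{both}
Let $v\in\cO$.
\begin{enumerate}
\item There are arbitrarily large families of attracting flags whose lines are null at $v$, such that the lines are distinct with no three concurrent, and the points are distinct with no three on a line.
\item Every non-empty invariant set of lines contains three non-concurrent lines of positive mass at $v$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take a loxodromic element. By Lemma~\ref{gen}, construct inductively a large finite set $F$ such that, for each sign, the flags $u(\xi_\pm,\alpha_\pm)$, $u\in F$, are in the stated position. Apply Lemma~\ref{null} and keep the more frequent sign.

(2) Take five lines in the set, no three concurrent. By compactness, for each nef $D$, three of them satisfy $\beta\cdot D\ge c|D|$. Choose distinct visible divisors $E_0,E_1,\dots$ in $\cO$ with the same image in $\Pic(X)/p$. Then $|E_n|\to\infty$. Let $\omega_n$ be a logarithmic form with visible poles $E_0$ and $E_n$. Expand it in a fixed basis of logarithmic forms. For large $n$, one coefficient $\psi$ has a pole along $E_n$. By Lemmas~\ref{J} and~\ref{mass}(1), three of the five lines satisfy
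\[c|E_n|\le h_\beta(\psi)\le\beta(E_n)+C.\]
So they have positive mass at $E_n$ for large $n$. Translate $E_n$ to $v$.
\end{proof}

\subsection{Two lines which do not meet}

We first restrict points to a divisor.

\begin{lem}\label{restr}
Let $v$ be visible, and let $\zeta_1,\dots,\zeta_s$ be points. On the vector space with basis $(\zeta_i)$ there is a symmetric form $q$, with non-negative entries and at most one positive direction, such that whenever $\zeta_i$ and $\zeta_j$ lie on a line $\alpha$:
\begin{enumerate}
\item $q(\zeta_i,\zeta_j)\le C\alpha(v)$;
\item $q(\zeta_i+\zeta_j,\zeta_i+\zeta_j)\ge c(\delta)\alpha(v)$ if their distance exceeds $\delta$.
\end{enumerate}
The constants do not depend on the points.
\end{lem}

\begin{proof}
Represent each $\zeta_i$ by a sequence in $\cN$. For each $N$, choose $D_i^{(N)}\in\cN_N$ which Lemma~\ref{reg} assigns to infinitely many of its terms. Take a model $Y$ on which these classes are defined and $v$ is a smooth divisor $E$. The matrices $(D_i^{(N)}D_j^{(N)}E)$ are bounded. They have at most one positive eigenvalue, by the Hodge index theorem on $E$. Let $q$ be a limit of these matrices as $N\to\infty$.

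Put $B_N=D_i^{(N)}+D_j^{(N)}$. Then $\alpha\cdot B_N\to0$. For every fixed model $Y_0$ containing $v$, Lemma~\ref{inc}(1) gives
\[B_N^2E\le B_N^2E_{Y_0}\le C\,\alpha\cdot E_{Y_0}+o(1).\]
This proves (1).

For (2), fix $N$ and $r>B_N^2E$, and write $c=c(\delta)$. Choose $A$ on $Y$ with $A$ and $A+E$ very ample. Let $\eps>0$ be rational. Summing suitable terms of the two sequences, we find a nef class $D$ with $\alpha\cdot D\le\eps^2$ and $D^2H\ge c$, such that $B_N-D$ is represented by an effective $\mathbb Q$-divisor not containing $v$. Put $L=D+\eps H$, so that $\vol L\ge3c\eps$. Let $Y'$ be a model above $Y$ on which $L$ is defined.

For divisible $m$, the sections of $mL$ inject into those of $m(B_N+\eps H)$, with the same order at $v$. If this order is less than $tm$, the leading coefficient gives a section of $m(B_N+\eps H+tA)|_E$. Counting sections, we obtain
\[\vol L-\vol(L-tE_{Y'})\le3t\,(B_N+\eps H+tA)^2E.\]
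Take $t=c\eps/r$. For small $\eps$ the right side is less than $3c\eps$, so $L-tE_{Y'}$ is big. Evaluating $\alpha$ on this class gives $t\,\alpha(v)\le\eps+\eps^2$. Let $\eps\to0$ to get $c\,\alpha(v)\le r$.
\end{proof}

\begin{prop}\label{one}
There are two flags whose lines have no common point.
\end{prop}

\begin{proof}
Suppose that the lines of any two flags meet. Fix a visible $v\in\cO$ and distinct elements $g_n$ of its stabilizer, with $\eta_{g_n^{-1}}$ convergent. By Lemma~\ref{both}(2), some line $\beta$ of a flag avoids the limit point and satisfies $\beta(v)>0$. Then $g_n\beta\cdot H\to\infty$. So the normalized lines $\beta_n=g_n\beta/(g_n\beta\cdot H)$ have masses $m_n=\beta_n(v)$ which are positive and tend to $0$. We may assume that $\beta_n\to\beta_\infty$.

Take nine null lines as in Lemma~\ref{both}(1), and discard those equal to $\beta$ or $\beta_\infty$. Each remaining line meets at most one other on $\beta$, and at most one other on $\beta_\infty$. So three of them, $\alpha_1,\alpha_2,\alpha_3$, meet $\beta$ in three distinct points and meet $\beta_\infty$ in three distinct points. For large $n$, apply Lemma~\ref{restr} to the seven points
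\[\zeta_i=\beta\cap\alpha_i,\qquad\zeta'_i=\beta_n\cap\alpha_i,\qquad\eta=\beta\cap\beta_n.\]
The $\zeta_i'$ are separated uniformly in $n$. Since $\alpha_i$ is null, $q$ vanishes on the span of $\zeta_i$ and $\zeta_i'$. For $i\ne j$ we therefore have
\[q(\zeta_i,\zeta_j)\asymp1,\qquad q(\zeta'_i,\zeta'_j)\asymp m_n.\]
Orthogonal isotropic vectors of a Lorentzian form are proportional. So $\zeta'_i=t_i\zeta_i$ modulo the kernel of $q$. The three relations $t_it_j\asymp m_n$ give $|t_i|\asymp\sqrt{m_n}$.

As $\eta\in\beta_n$, both $q(\eta,\eta)$ and $q(\eta,\zeta'_i)$ are at most $Cm_n$. Hence $q(\eta+\zeta_i,\eta+\zeta_i)\le C\sqrt{m_n}$. But $\eta$ also lies on $\beta$, at a definite distance from $\zeta_1$ or from $\zeta_2$. For large $n$ this contradicts Lemma~\ref{restr}(2).
\end{proof}

\subsection{Two points which are not collinear}

\begin{prop}\label{two}
There are two flags whose points lie on no common line.
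\end{prop}

\begin{proof}
Suppose that any two distinct points $\xi,\xi'$ of flags lie on a line. We call it the \emph{secant} $(\xi\xi')$. By Lemma~\ref{gen}, each such point then lies on two lines. So if $D_n\to\xi$ and $D'_n\to\xi'$, Lemma~\ref{inc} gives
\begin{equation}\label{sec}
(\xi\xi')=\lim\frac{D_nD'_n}{D_nD'_nH},\qquad\liminf D_nD'_nH>0.
\end{equation}

\emph{Step 1: $b/a$ is unbounded.} Otherwise $a\asymp b$. Then every line belongs to a flag, and $\alpha_x\cdot\eta_y\asymp\alpha_y\cdot\eta_x$. So for two flags, $\xi\in\alpha'$ if and only if $\xi'\in\alpha$. Take opposite flags $(\xi_\pm,\alpha_\pm)$, and complete $\beta=(\xi_+\xi_-)$ to a flag $(\xi,\beta)$. Then $\xi$ lies on $\beta$, $\alpha_+$ and $\alpha_-$. But $\beta\cap\alpha_+=\xi_+\notin\alpha_-$, a contradiction.

\emph{Step 2: contracted pencils.} Choose $x_n$ with $b(x_n)/a(x_n)\to\infty$, so that $\eps(x_n^{-1})\to0$. After extraction, Lemma~\ref{close} applies to $(ux_n)^{-1}$ for generic $u$. We obtain $g=ux_n$ and a point $\xi_1$ with $g\xi_1=\lambda\xi_1$ and $\lambda\asymp b(x_n)$. Since $a(g^j)\le(Ca(x_n))^j$, we have $\lambda^{-j}a(g^j)\to0$ if $n$ is large. The point $\xi_1$ belongs to a flag, because it is the limit of $g^j\xi$ for a generic point $\xi$ of a flag. By \eqref{sec} and \eqref{siu}, every secant $\beta$ through $\xi_1$ satisfies
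\begin{equation}\label{contr}
\beta\cdot H_{g^j}\le C_\beta\lim_n|g^{-j}D_n|\,|g^{-j}D'_n|\le C_\beta\,\lambda^{-j}a(g^j)\longrightarrow0.
\end{equation}

Call the translates of $\xi_1$ \emph{flat}. Let $\beta_0,\beta_1,\beta_2$ be secants through a flat point, with $\beta_1\neq\beta_2$. We claim that for every $v$,
\begin{equation}\label{har}
\beta_0(v)\le C\|\beta_1-\beta_2\|^{-2}\bigl(\beta_1(v)+\beta_2(v)\bigr).
\end{equation}
Indeed, by \eqref{sec} we can write $\beta_i=\lim P_i\Omega$, with $|\Omega|=1$ and $P_iH\Omega=1$. By \eqref{H2}, $P_1P_2\Omega\ge c\|\beta_1-\beta_2\|^2-o(1)$. By \eqref{H1}, $P_0P_i\Omega\le2$. Now \eqref{H1} with $D=P_1+P_2$ gives $\beta_0\le C\|\beta_1-\beta_2\|^{-2}(\beta_1+\beta_2)$ on nef classes. By \eqref{contr}, translates of a fixed transcendence basis have arbitrarily small $(\beta_1+\beta_2)$-height. So \eqref{har} follows from Lemma~\ref{flat}.

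\emph{Step 3: a null pencil.} There is $v\in\cO$ such that $g^{-j}v$ is hidden for all large $j$. To see this, let $V=V(X)\cap\cO$. The index $\gamma\mapsto\#(\gamma V\setminus V)-\#(V\setminus\gamma V)$ is a homomorphism, hence zero. Each $g$-orbit changes between visible and hidden only finitely often, and only finitely many change at all. If no such $v$ existed, the hidden elements of $\cO$ would lie in finitely many $g$-orbits, each visible near $-\infty$. At least one would be hidden near $+\infty$, and $g$ would have positive index. Fix such a $v$. By Lemma~\ref{mass}(1) and \eqref{contr}, all secants through $\xi_1$ are null at $v$.

\emph{Step 4: propagation.} Let $\xi^*\ne\xi_1$ be flat. By Lemma~\ref{both}(1), some loxodromic $f$ has an attracting flag $(\xi,\alpha)$ with $\alpha(v)=0$, $\xi_1\notin\alpha$ and $\xi\notin(\xi_1\xi^*)$. Apply $f^n$ to a generic translate of a flat point and of a secant through it. We obtain flat points $\xi'_n\to\xi$ and secants $\beta'_n\ni\xi'_n$ with $\beta'_n\to\alpha$. By Lemma~\ref{mass}(3), $\beta'_n(v)\to0$.

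The secants $(\xi'_n\xi_1)$ are null at $v$. They stay away from $\alpha$, since they contain $\xi_1$. So \eqref{har}, applied at $\xi'_n$, shows that the mass of $(\xi'_n\xi^*)$ tends to $0$. These secants stay away from the null secant $(\xi_1\xi^*)$, since $\xi'_n\to\xi$. So \eqref{har}, applied at $\xi^*$, shows that all secants through $\xi^*$ are null at $v$.

Thus every secant through a flat point is null at $v$. This contradicts Lemma~\ref{both}(2).
\end{proof}

\subsection{Proof of the main result}

\begin{lem}\label{good}
There is a loxodromic element with $\alpha_++\alpha_-\ge c$ on $\Pi$ and $\xi_++\xi_-\ge c$ on $\Lambda$.
\end{lem}

\begin{proof}
By compactness, the conclusions of Propositions~\ref{one} and~\ref{two} define open invariant sets $U_1$ and $U_2$ of pairs of opposite flags. By Lemma~\ref{dense}, $U_i$ contains the attracting and repelling flags $(\phi_i^+,\phi_i^-)$ of a loxodromic element $f_i$. After conjugating $f_1$ by a generic element, $\phi_2^+$ and $\phi_1^-$ are opposite. The pair $(\phi_2^+,\phi_1^-)$ tends to $(\phi_1^+,\phi_1^-)$ under $f_1^n$, and to $(\phi_2^+,\phi_2^-)$ under $f_2^{-n}$. So it lies in $U_1\cap U_2$, and we apply Lemma~\ref{dense} once more. The lower bounds follow by compactness, since each $\alpha_x$ is positive on $\Pi$.
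\end{proof}

Fix such an element $f$, and write $f^{\pm1}\alpha_\pm=\lambda_\pm\alpha_\pm$. Put $A(x,y)=H_x^2H_y\ge1$. By \eqref{siu}, for large $C$ the formula
\[\rho(x,y)=\log\bigl(C\,A(x,y)A(y,x)\bigr)\qquad(x\neq y)\]
defines a left-invariant distance on $\Gamma$ with finite balls. By \eqref{asym}, $\rho(f^i,f^j)=|i-j|\log(\lambda_+\lambda_-)+O(1)$.

\begin{lem}\label{constr}
There is a map $\pi\colon\Gamma\to\langle f\rangle$, at bounded distance from the identity on $\langle f\rangle$, such that whenever $\rho(\pi x,\pi y)\ge C$,
\begin{equation}\label{con}
\rho(x,y)\ge\rho(x,\pi x)+\rho(\pi x,\pi y)+\rho(\pi y,y)-C.
\end{equation}
\end{lem}

\begin{proof}
The ratio $(\alpha_+\cdot\eta_{f^{-j}y})/(\alpha_-\cdot\eta_{f^{-j}y})$ is multiplied by $\lambda_+\lambda_-$ when $j$ increases by one. Choose $j=j(y)$ for which it is closest to $1$. By Lemma~\ref{good}, both $\alpha_\pm\cdot\eta_{f^{-j}y}$ are then at least $c$. Similarly, choose $i=i(x)$ so that both $\alpha_{f^{-i}x}\cdot\xi_\pm$ are at least $c$. Apply \eqref{asym} to $f^{i-j}$. For $|i-j|\ge C$ it gives
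\[A(x,y)\ge c\,A(x,f^i)\,A(f^i,f^j)\,A(f^j,y).\]
Taking $x=y$ shows that $i(x)-j(x)$ is bounded. Put $\pi x=f^{j(x)}$, and multiply the inequalities for $(x,y)$ and $(y,x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Section~1 and Proposition~\ref{fixed}, it remains to show that $\Gamma$ is acylindrically hyperbolic under the assumptions of this section. We check the projection axioms of \cite{BBF}. By \eqref{con}, $\rho(\pi x,\pi y)\le\rho(x,y)+C$, and $\pi$ is within bounded distance of the nearest point projection.

Suppose that $\pi(\gamma\langle f\rangle)$ has large diameter. Choose $x,y\in\gamma\langle f\rangle$ with distant projections. Many $z\in\gamma\langle f\rangle$ lie between $x$ and $y$ and project between $\pi x$ and $\pi y$, far from both. For these, $\rho(x,z)+\rho(z,y)\le\rho(x,y)+C$, so \eqref{con} gives $\rho(z,\pi z)\le C$. Since balls are finite, $(\pi z)^{-1}z$ takes some value twice. Hence $\gamma$ lies in the commensurator $G$ of $\langle f\rangle$. The same bound shows that $G$ is a finite union of double cosets of $\langle f\rangle$, so $G$ is virtually cyclic. Thus the nearest point projections $\pi_Y$ between distinct cosets of $G$ have uniformly bounded images.

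Let $Y\ne Z$ be cosets and let $x\in\Gamma$. Put $s=\rho(\pi_Yx,\pi_YZ)$ and $t=\rho(\pi_Zx,\pi_ZY)$. If both are large, \eqref{con} gives $\rho(x,Z)\ge\rho(x,Y)+s-C$ and $\rho(x,Y)\ge\rho(x,Z)+t-C$, which is absurd. So one of $s,t$ is bounded. Finally, if $x$ and $y$ have distant projections on $Y$, then $\rho(x,Y)\le\rho(x,y)+C$. This happens for only finitely many $Y$.

These are the three axioms. By \cite[Theorems A and B]{BBF}, $\Gamma$ acts on a quasi-tree in which the Cayley graphs of the cosets embed isometrically, with uniformly bounded projections onto one another. So $f$ is loxodromic on it. Given $r$, an element which moves two sufficiently distant points of $G$ by at most $r$ must preserve $G$. There are finitely many such elements. Hence $f$ satisfies WPD, and Theorem~\ref{DGO} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{simple} and Corollary~\ref{SQ}]
An infinite simple group has no non-trivial finite quotient. If it were a finitely generated subgroup of $\Bir(X)$, it would be acylindrically hyperbolic by Theorem~\ref{main}, hence not simple.

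Now let $\Gamma$ be infinite and finitely generated, with finite quotients of bounded order. It has a smallest subgroup of finite index, to which Theorem~\ref{main} applies. This subgroup is therefore SQ-universal, and so is $\Gamma$ by \cite{Neu}.
\end{proof}

\begin{thebibliography}{BPP}
\bibitem[AMS]{AMS} H.~Abels, G.~Margulis, G.~Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).
\bibitem[BBF]{BBF} M.~Bestvina, K.~Bromberg, K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).
\bibitem[BLZ]{BLZ} J.~Blanc, S.~Lamy, S.~Zimmermann, \emph{Quotients of higher-dimensional Cremona groups}, Acta Math. 226 (2021).
\bibitem[BPP]{BPP} L.~Brailovsky, D.~Pasechnik, C.~Praeger, \emph{Subsets close to invariant subsets for group actions}, Proc. Amer. Math. Soc. 123 (1995).
\bibitem[CC]{CC} S.~Cantat, Y.~Cornulier, \emph{Commensurating actions of birational groups and groups of pseudo-automorphisms}, J. \'Ec. polytech. Math. 6 (2019).
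\bibitem[CL]{CL} S.~Cantat, S.~Lamy, \emph{Normal subgroups in the Cremona group}, Acta Math. 210 (2013).
\bibitem[Cor]{Cor} Y.~Cornulier, \emph{Sofic profile and computability of Cremona groups}, Michigan Math. J. 62 (2013).
\bibitem[CJS]{CJS} V.~Cossart, U.~Jannsen, S.~Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.
\bibitem[CP]{CP} V.~Cossart, O.~Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I, II}, J. Algebra 320 (2008) and 321 (2009).
\bibitem[DGO]{DGO} F.~Dahmani, V.~Guirardel, D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).
\bibitem[DF]{DF} N.-B.~Dang, C.~Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. 194 (2021).
\bibitem[HY]{HY} N.~Hara, K.~Yoshida, \emph{A generalization of tight closure and multiplier ideals}, Trans. Amer. Math. Soc. 355 (2003).
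\bibitem[Jou]{Jou} J.-P.~Jouanolou, \emph{Hypersurfaces solutions d'une \'equation de Pfaff analytique}, Math. Ann. 232 (1978).
\bibitem[Kee]{Kee} D.~Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. 130 (2008).
\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.
\bibitem[LS]{LS} H.-Y.~Lin, E.~Shinder, \emph{Motivic invariants of birational maps}, Ann. of Math. 199 (2024).
\bibitem[Lon]{Lon} A.~Lonjou, \emph{Non simplicit\'e du groupe de Cremona sur tout corps}, Ann. Inst. Fourier 66 (2016); arXiv:1503.03731.
\bibitem[LU]{LU} A.~Lonjou, C.~Urech, \emph{Actions of Cremona groups on CAT(0) cube complexes}, Duke Math. J. 170 (2021).
\bibitem[Mus]{Mus} M.~Musta\c t\u a, \emph{The non-nef locus in positive characteristic}, Clay Math. Proc. 18 (2013).
\bibitem[Neu]{Neu} P.~M.~Neumann, \emph{The SQ-universality of some finitely presented groups}, J. Austral. Math. Soc. 16 (1973).
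\bibitem[Osi]{Osi} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem[Ure]{Ure} C.~Urech, \emph{Simple groups of birational transformations in dimension two}, Comment. Math. Helv. 95 (2020).
\end{thebibliography}

\end{document}
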